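\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\noi}{\noindent}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\ld}{\lambda}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\dx}{\partial_x}
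\newcommand{\dt}{\partial_t}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1 \rangle}

\begin{document}

\title[Gibbs measure for the modified fractional KdV]
{Invariance of the Gibbs measure for the periodic modified fractional KdV equation in the full subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $\dt u=\dx(|D|^\al u\pm u^3)$ on the circle, which connects the modified Benjamin--Ono equation ($\al=1$) to the modified KdV equation ($\al=2$). For every $\al\in(1,2]$ and both signs, we construct a global flow on a set of full Gibbs measure and prove that the measure is invariant. The flow is the limit of the Galerkin approximations, and it is the only solution whose fixed-time laws are dominated by the Gibbs measure. The main step is an $H^{-1}$-bound on the linearized flow, obtained from a normal form which removes the interactions in decreasing order of their resonance function.
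\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gibbs measures and derivative nonlinearities}

In \cite{BO94}, Bourgain proved that the Gibbs measures of the periodic KdV and modified KdV equations are invariant. His method requires a local well-posedness theory on the support of the measure. Such a theory was later provided by Richards \cite{R} for the quartic KdV equation and by Chapouto--Kishimoto \cite{CK} for all higher powers. In these works, the third order dispersion is just strong enough to recover the derivative in the nonlinearity. Deng \cite{D} treated the Benjamin--Ono equation, for which this is no longer true, by means of a gauge transform.

When no local theory is available, compactness arguments still produce stationary weak solutions. See Burq--Thomann--Tzvetkov \cite{BTT}, Oh--Richards--Thomann \cite{ORT}, and, for the defocusing generalized Benjamin--Ono equations, Li--Oh--Zheng \cite{LOZ}. These solutions come without uniqueness, and the construction does not show that they are determined by their initial data.

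This raises the question of how little dispersion suffices for a Gibbs measure to carry a genuine flow. For the cubic fractional Schr\"odinger equation on the circle, which has no derivative in the nonlinearity, the question was studied by Sun--Tzvetkov \cite{ST} and Liang--Wang \cite{LW}. We answer it for the cubic equation of KdV type, up to the critical endpoint.

\subsection{Modified fractional KdV equation}

Let $1<\al\le2$ and $\kappa=\pm1$. We consider real-valued solutions of
\begin{equation}\label{eq}
\begin{cases}
\dt u=\dx\big(|D|^\al u+\kappa u^3\big)\\
u|_{t=0}=u_0,
\end{cases}
\quad x\in\T=\R/2\pi\Z .
\end{equation}
This is also called the modified dispersion generalized Benjamin--Ono equation. Let $\g$ be the law of
\begin{equation}\label{data}
\sum_{n\in\Z}\frac{g_n}{\sqrt{1+|n|^\al}}\,e^{inx},
\end{equation}
where $\{g_n\}_{n\ge0}$ are independent standard Gaussians, real for $n=0$ and complex for $n\geq 1$, and $g_{-n}=\overline{g_n}$. The Gibbs measure is
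\begin{equation}\label{gibbs}
d\mu=Z^{-1}\ind_{\{\|u\|_{L^2}\le B\}}\exp\Big(-\frac\kappa4\int u^4\Big)\,d\g,
\end{equation}
where $\int$ denotes the average over $\T$ and $0<B<\infty$. In the defocusing case $\kappa=1$, we also allow $B=\infty$. The series \eqref{data} belongs to $H^\sigma(\T)$ almost surely (a.s.) if and only if $\sigma<\frac{\al-1}2$.

For $\al<2$, the problem \eqref{eq} is quasilinear. A wave of frequency $n$ interacting with two low frequencies gains only $|n|^{\al/2}$ in the usual $X^{s,b}$ estimates, which does not compensate for the derivative. Molinet--Tanaka \cite{MT} proved local well-posedness in $H^\sigma(\T)$ for $\sigma\ge1-\frac\al4$, $\sigma>\frac12$. For $\al=1$, Guo--Lin--Molinet \cite{GLM} reached $H^{1/2}(\T)$. See also \cite{BCS, S} for the deterministic theory. The regularity of \eqref{data} lies below these thresholds, and it tends to $0$ as $\al\to1$. To our knowledge, a flow on the support of $\mu$ has not been constructed in the literature for any $\al<2$.

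Let $\Pi_N$ be the projection onto the frequencies $|n|\le N$, and let $u^N$ solve
\begin{equation}\label{galerkin}
\dt u^N=\dx\big(|D|^\al u^N+\kappa\,\Pi_N((u^N)^3)\big),\qquad u^N(0)=\Pi_Nu_0 .
\end{equation}

\begin{theorem}\label{THM}
Let $1<\al\le2$ and $\kappa=\pm1$. There is a measurable map $u_0\mapsto(U_tu_0)_{t\in\R}$, defined for $\mu$-almost every $u_0$, with the following properties.
\begin{enumerate}
\item[(i)] The function $u(t)=U_tu_0$ belongs to $C(\R;H^\sigma(\T))\cap L^q_{\rm loc}(\R\times\T)$ for all $\sigma<\frac{\al-1}2$ and $q<\infty$, and it solves \eqref{eq} in the sense of distributions. For every $T>0$, we have $u^N\to u$ in $C([-T,T];H^\sigma(\T))$ in $\mu$-probability.

\item[(ii)] For all $t,r\in\R$, we have $(U_t)_*\mu=\mu$, and $U_{t+r}=U_t\circ U_r$ holds $\mu$-a.s.

\item[(iii)] Let $u$ be a random element of $C([-T,T];H^{-1}(\T))$, on any probability space, such that $\operatorname{Law}(u(t))\le C\mu$ for some constant $C$ and all $|t|\le T$. If $u$ a.s.~solves the equation in \eqref{eq} in the sense of distributions, then a.s.~$u(t)=U_t(u(0))$ for all $|t|\le T$.
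\end{enumerate}
\end{theorem}

\begin{remark}\rm
The value $\al=1$ is critical in several respects. The equation is then $L^2$-critical. The series \eqref{data} is no longer a function, so that \eqref{eq} and \eqref{gibbs} have to be renormalized. It is also the threshold predicted by the probabilistic scaling heuristic of Deng--Nahmod--Yue \cite{DNY}, which assigns the relative size $|n|^{3(1-\al)/2}$ to the first nonlinear correction at frequency $n$. We do not treat this endpoint, nor higher powers.
\end{remark}

\begin{remark}\rm
By (iii), every stationary weak solution with law $\mu$ is a function of its initial datum. The uniqueness class is that of DiPerna--Lions theory; see Ambrosio--Figalli \cite{AF} for its version on Wiener space. We do not claim uniqueness among all distributional solutions with a given datum.
\end{remark}

\subsection{Outline of the argument}

After a translation in $x$, the error made by truncating the nonlinearity at frequency $N$ is $O(N^{-(\al-1)/2})$ in $H^{-1}$ at each fixed time. It is therefore enough to show that the truncated flow amplifies $H^{-1}$-perturbations by at most $N^{o(1)}$.

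To this end, we substitute the equation once into the non-resonant terms and estimate the outcome using randomness. Such a second iteration was used for KdV by Bourgain \cite{BO97}, and with random data by Oh \cite{OH} and Richards \cite{R}. Normal forms for the linearized equation appear, for example, in Ai--Liu \cite{AL}. For \eqref{eq}, removing all the non-resonant terms at once leaves a remainder which still loses derivatives, because a small divisor from one interaction meets the large time derivative created by another. We instead remove the interactions continuously, in decreasing order of their resonance function. This is the ordering of the flow equations of G\l azek--Wilson \cite{GW} and Wegner \cite{W}; see also Treschev \cite{TR}. At each stage the two interactions then have compatible sizes, and cancellations in their Poisson bracket give a remainder whose derivative is bounded on typical data. All the multilinear estimates are at a fixed time. No space-time norm or lattice point counting is needed.

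Section \ref{SEC:2} fixes the notation, and Section \ref{SEC:3} collects preliminary lemmata. The bound on the linearized flow is proved in Section \ref{SEC:4}. In Section \ref{SEC:5}, we deduce Theorem \ref{THM}. There, as in Bourgain--Bulut \cite{BB}, the invariance of the truncated measures takes the place of a priori estimates.

\section{Notation}\label{SEC:2}

Set $\dl=\al-1$, $\omega(\xi)=\xi|\xi|^\al$, and $\jb n=1+|n|$. We fix $s\in(\frac12,\frac\al2)$ and define
\[
\|u\|_\F=\sup_n\,\jb n^s|\ft u(n)| .
\]
Thus $\F\subset H^\sigma$ for $\sigma<s-\frac12$, and in particular $\F\subset L^2$. We write $\|\cdot\|_{\rm op}$ for the operator norm on $H^{-1}$, and $\tau_yu=u(\cdot+y)$. The letter $M$ denotes a dyadic number $\ge1$. Implicit constants may depend on $\al$, $s$ and on exponents such as $q$ and $\eps$, but never on $N$, $M$, or the parameter $K$ of Section \ref{SEC:4}.

Let $\Gamma_k=\{(n_1,\dots,n_k)\in\Z^k:\sum n_j=0\}$ and $n_*=\max|n_j|$. For a function $f$ on $\Gamma_k$, set
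\[
\M_k[f](u)=\sum_{\Gamma_k}f(n_1,\dots,n_k)\prod_{j=1}^k\ft u(n_j).
\]
The resonance function is $\Omega=\sum_j\omega(n_j)$. The {\it pair sums} of a quadruple in $\Gamma_4$ are $n_1+n_2$, $n_1+n_3$, and $n_1+n_4$. We denote their absolute values, in increasing order, by $\fa\le\fb\le\fc$.

Let $E_N$ be the space of real trigonometric polynomials of degree at most $N$. A function on $E_N$ is regarded as a random variable under $\g$ by composing it with $\Pi_N$. The marginal of $\g$ on $E_N$ has density proportional to $\exp(-H_2(u)-\frac12\int u^2)$, where $H_2(u)=\frac12\int u|D|^\al u$.

For real polynomials $F,G$ on $E_N$, let $X_F=\dx\nabla F$ and $\{F,G\}=\int\nabla F\,\dx\nabla G$. Then
\begin{equation}\label{lie}
X_{\{F,G\}}=DX_F\,X_G-DX_G\,X_F,\qquad \{\M_k[f],H_2\}=\M_k[i\Omega f].
\end{equation}
The field $X_F$ is divergence free. If $F$ is translation invariant, the flow of $X_F$ preserves the $L^2$-norm and is therefore global.

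\section{Basic lemmata and truncated flows}\label{SEC:3}

We begin with the resonance function.

\begin{lemma}\label{LEM:res}
On $\Gamma_4$, we have
\begin{equation}\label{res}
\fc\sim n_*,\qquad \big||n_i|-|n_j|\big|\le2\fb,\qquad |\Omega|\sim\fa\,\fb\,n_*^{\dl}.
\end{equation}
Moreover, let $\psi\in C^2$ be odd, with $\psi''$ absolutely continuous and $|\psi'''(\xi)|\le A|\xi|^{\al-2}$ a.e.~on $[-n_*,n_*]$. Then $|\sum_j\psi(n_j)|\lesssim A|\Omega|$.
\end{lemma}

\begin{proof}
If $a,b,c$ are the pair sums, the eight numbers $\pm n_j$ are $\frac12(\pm a\pm b\pm c)$. This gives the first two claims. It also gives, for $abc\neq0$,
\[
\sum_j\psi(n_j)=\frac{abc}2\int_{[-\frac12,\frac12]^3}\psi'''(a\theta_1+b\theta_2+c\theta_3)\,d\theta .
\]
The sum vanishes if $abc=0$. Now $\omega'''(\xi)$ is a positive multiple of $|\xi|^{\al-2}$, so the last claim follows. For $\psi=\omega$, the integral is $\gtrsim n_*^{\al-2}$ since $\al\le2$. It is $\lesssim n_*^{\al-2}$ since $\al>1$, as one sees by integrating first in the variable with the largest coefficient.
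\end{proof}

We use Gaussian hypercontractivity in the following form \cite[Section 3.2]{LT}. If $F$ is a polynomial of degree at most $k$ in Gaussian variables, with values in a normed space, then $\|F\|_{L^q}\lesssim_k q^{k/2}\|F\|_{L^2}$, uniformly in $q\ge2$. Consequently,
\begin{equation}\label{tail}
\PP\big(\|F\|>\ld\|F\|_{L^2}\big)\lesssim e^{-c\ld^{2/k}} .
\end{equation}
Next, let $\{f_j\}$ be $O(M)$ random trigonometric polynomials of degree $O(M)$, whose coefficients are Gaussian polynomials of bounded degree. Bernstein's inequality $\|f_j\|_{L^\infty_x}\lesssim M^{1/r}\|f_j\|_{L^r_x}$ with $r$ large gives
\begin{equation}\label{sup}
\big\|\max_j\|f_j\|_{L^\infty_x}\big\|_{L^q}\lesssim M^\eps\sup_{j,x}\big(\E|f_j(x)|^2\big)^{1/2}.
\end{equation}

The next lemma shows that \eqref{gibbs} is well defined. Its proof follows \cite{BO94}.

\begin{lemma}\label{LEM:int}
For all finite $B$ and $r$, the function $\ind_{\{\|\Pi_Nu\|_{L^2}\le B\}}\exp(r\|\Pi_Nu\|_{L^4}^4)$ is bounded in $L^1(\g)$, uniformly in $N\le\infty$.
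\end{lemma}

\begin{proof}
Let $w=\Pi_Nu$, let $\ld$ be large, and set $L=c\ld^4$. If $\|w\|_{L^2}\le B$ and $c=c(B)$ is small, then $\|\Pi_Lw\|_{L^4}\le\ld/2$. The random variable $\|(1-\Pi_L)w\|_{L^4}$ has bounded mean. Since $H^{1/4}\subset L^4$, it is a Lipschitz function of $\{g_n\}$ with constant $O(L^{1/4-\al/2})$. Gaussian concentration yields
\[
\g\big(\|w\|_{L^2}\le B,\ \|w\|_{L^4}>\ld\big)\lesssim e^{-c\ld^2L^{\al-1/2}}= e^{-c'\ld^{4\al}},
\]
and $4\al>4$.
\end{proof}

As in \cite{BO94}, a translation with speed $3\kappa\int u^2$ replaces the nonlinearity $\kappa u^3$ by
\[
\NN(v)=\kappa\Big(v^3-3v\int v^2\Big).
\]
Fix a smooth even function $p:\R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Let $P_N$ be the multiplier $p(n/N)$. For $Q\in\{\Pi_N,P_N\}$, consider
\begin{equation}\label{trunc}
\dt v=\dx\big(|D|^\al v+\NN_Q(v)\big),\qquad \NN_Q(v)=Q\NN(Qv).
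\end{equation}
This equation is linear on $E_N^\perp$. On $E_N$, it is the flow of the Hamiltonian $H_2+G^Q$, where
\[
G^Q(v)=\frac\kappa4\Big\{\int(Qv)^4-3\Big(\int(Qv)^2\Big)^2\Big\}.
\]
We denote its flow by $\Phi^Q_t$.

\begin{lemma}\label{LEM:trunc}
Let $Q\in\{\Pi_N,P_N\}$, $B<\infty$, and $1\le q<\infty$. Uniformly in $t$, we have
\begin{gather}
\big\|\ind_{\{\|\Pi_Nu\|_{L^2}\le B\}}\,f\circ\Phi^Q_t\big\|_{L^q(\g)}\lesssim_B\|f\|_{L^{4q}(\g)},\label{transfer}\\
\|\NN\|_{L^q(\g;L^2)}\lesssim1,\qquad\|\NN_Q-\NN\|_{L^q(\g;L^2)}\lesssim N^{-\dl/2}.\label{consist}
\end{gather}
\end{lemma}

\begin{proof}
The measure $\ind_{\{\|\Pi_Nu\|_{L^2}\le B\}}e^{-G^Q}d\g$ is invariant under $\Phi_t^Q$, by Liouville's theorem on $E_N$ and rotation invariance on $E_N^\perp$. We pass from $\g$ to this measure and back by the Cauchy--Schwarz inequality and Lemma \ref{LEM:int}. This gives \eqref{transfer}. For \eqref{consist}, write
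\[
\NN_Q(u)-\NN(u)=Q\big(\NN(Qu)-\NN(u)\big)-(1-Q)\big(\NN(u)-\NN(\Pi_{N/6}u)\big).
\]
The Gaussian fields $(1-Q)u$ and $(1-\Pi_{N/6})u$ have pointwise variance $O(N^{-\dl})$, and $u$ has finite variance. It remains to use H\"older's inequality.
\end{proof}

\section{On the linearized flow}\label{SEC:4}

Throughout this section, we work on $E_N$ and write $P=P_N$, $H=H_2+G^{P}$, and $\Phi_t=\Phi^{P}_t$. Our goal is the following proposition.

\begin{proposition}\label{PROP:lin}
Let $\Lambda\ge1$ and $\BB=\{u\in E_N:\|u\|_\F\le\Lambda\}$. There are functions $\rho_M\ge0$ on $E_N$, $M\le N$, with sum $\rho=\sum_M\rho_M$, such that the following holds. The constants may depend on $\Lambda$, and $C_1\ge2$ is an absolute constant.
\begin{enumerate}
\item[(i)] $\|\ind_\BB\,\rho_M\|_{L^q(\g)}\lesssim M^{-\dl/3}$ for all $q<\infty$.
\item[(ii)] $|\rho_M(u)-\rho_M(u')|\lesssim M^{C_1}\|u-u'\|_{H^{-1}}$ for $u,u'\in\BB$.
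\item[(iii)] If $\Phi_ru\in\BB$ for all $0\le r\le t$, then
\[
\|D\Phi_t(u)\|_{\rm op}\le4\exp\Big(C\int_0^t\big(1+\rho(\Phi_ru)\big)dr\Big).
\]
\end{enumerate}
\end{proposition}

\subsection{Overview; the normal form flow}

Let $\eta$ be smooth and even, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For $K\ge1$, define the real polynomials
\begin{align*}
G_K(u)&=\frac\kappa4\Big\{\M_4\big[\eta(\Omega/K)\big](Pu)-3\Big(\int(Pu)^2\Big)^2\Big\},\\
\chi_K(u)&=\frac\kappa4\,\M_4\big[iK^{-1}\eta'(\Omega/K)\big](Pu),\qquad R_K=\{\chi_K,G_K\}.
\end{align*}
Set $H_K=H_2+G_K$ and $\dot G_K=K\partial_KG_K$. By \eqref{lie}, we have
\begin{equation}\label{homol}
\{\chi_K,H_2\}=\dot G_K .
\end{equation}
For $K\gg N^3$, we have $H_K=H$ and $\chi_K=0$. We define $u_K=\Psi_K(u)$ by
\[
K\partial_Ku_K=X_{\chi_K}(u_K),\qquad u_K=u\quad\text{for }K\gg N^3 .
\]
The map $\Psi_K$ preserves the Lebesgue measure and the $L^2$-norm. It conjugates the flow of $H$ to that of $H_K$, up to the defect
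\[
y_K(u)=D\Psi_K(u)X_H(u)-X_{H_K}(u_K).
\]
By \eqref{lie} and \eqref{homol}, the defect satisfies
\begin{equation}\label{defect}
K\partial_Ky_K=DX_{\chi_K}(u_K)\,y_K+X_{R_K}(u_K),\qquad y_K=0\quad\text{for }K\gg N^3 .
\end{equation}

The generator $\chi_K$ obeys deterministic estimates. Let $T_K$ be the symmetric trilinear map with $X_{\chi_K}(u)=T_K(u,u,u)$.

\begin{lemma}\label{LEM:chi}
For $\mathcal X=\F$ and for $\mathcal X=H^{-1}$, we have
\[
\|T_K(f,g,h)\|_{\mathcal X}\lesssim K^{-\dl/6}\|f\|_\F\|g\|_\F\|h\|_{\mathcal X}.
\]
\end{lemma}

\begin{proof}
Let $n_1,n_2,n_3$ be the frequencies of $f,g,h$, and let $-n_4$ be the output frequency. On the support of $\eta'(\Omega/K)$, we have $\fa\ge1$ and $K\sim\fa\fb n_*^\dl\lesssim n_*^3$. Hence the multiplier of $T_K$ is bounded by a constant times
\[
K^{-\dl/6}\frac{|n_4|}{\fa\,\fb\,n_*^{\dl/2}} .
\]
We omit the factor $K^{-\dl/6}$ below.

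\smallskip\noi
$\bullet$ {\bf Case 1:} $\fb\le n_*/4$.
\quad By \eqref{res}, all $|n_j|$ are comparable. After inserting the weights of either norm, the kernel is
$\lesssim n_*^{1-2s}(\fa\fb)^{-1}n_*^{-\dl/2}\lesssim(\fa\fb)^{-1-\dl/4}$.
When one frequency is fixed, $(\fa,\fb)$ determines the quadruple up to $O(1)$ choices. This gives the bound in $\F$, and Schur's test gives the bound in $H^{-1}$.

\smallskip\noi
$\bullet$ {\bf Case 2:} $\fb>n_*/4$.
\quad For $\mathcal X=H^{-1}$, the multiplier times $\jb{n_3}/\jb{n_4}$ is $O(\fa^{-1-\dl/2})$. We fix the smallest pair sum and apply the Cauchy--Schwarz inequality to each of the two corresponding pairs. This bounds the dual quadrilinear form by the product of four $\ell^2$-norms, which suffices since $\F\subset L^2$. For $\mathcal X=\F$, we may assume by symmetry that $a=n_1+n_2$ is the smallest pair sum. The claim then follows from
\[
\sum_{a\ne0}|a|^{-1-\dl/2}\jb{a+n_4}^{-s}\sum_{n_1+n_2=a}\jb{n_1}^{-s}\jb{n_2}^{-s}\lesssim\jb{n_4}^{-s}.\qedhere
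\]
\end{proof}

\subsection{Cancellations in the sextic remainder}

Let $(n_1,\dots,n_6)\in\Gamma_6$ with $n_*\ge1$. For a three-element set $A\subset\{1,\dots,6\}$, put $d_A=\max_{i,j\in A}\big||n_i|-|n_j|\big|$ and
\[
\beta_A=\begin{cases}n_*/\jb{d_A}&\text{if }\min_{j\in A}|n_j|\ge n_*/400,\\ 1&\text{otherwise.}\end{cases}
\]
Note that $\beta_A\ge\frac12$.

\begin{lemma}\label{LEM:symbol}
We have $R_K=\M_6[r_K]$, where $r_K$ is symmetric, vanishes unless $n_*\le N$ and $K\lesssim n_*^3$, and satisfies
\begin{equation}\label{symbol}
|r_K|\lesssim n_*^{-\al}\sum_{|A|=3}\beta_A\beta_{A^c}.
\end{equation}
\end{lemma}

\begin{proof}
Every term contains the factor $\prod_{j=1}^6 p(n_j/N)$. We drop it and assume $n_*\le N$. The restriction $K\lesssim n_*^3$ comes from the support of $\eta'$. Let $\varphi(\xi)=\xi\,p(\xi/N)^2$. This function is odd, $|\varphi(\xi)|\le|\xi|$, and $|\varphi^{(k)}|\lesssim N^{1-k}$.

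The second term of $G_K$ contributes to $R_K$ a constant multiple of $\int(Pu)^2$ times the quartic form with symbol $K^{-1}\eta'(\Omega/K)\sum_{j\le4}\varphi(n_j)$. Since $|\varphi'''(\xi)|\lesssim N^{-\al}|\xi|^{\al-2}$ on $[-N,N]$, Lemma \ref{LEM:res} bounds this symbol by $CN^{-\al}\le Cn_*^{-\al}$. This is acceptable.

We turn to the first term of $G_K$. Write $n_J=\sum_{j\in J}n_j$. For $|A|=3$, let $q_A\in\Gamma_4$ consist of $n_j$, $j\in A$, and $-n_A$. Up to sign, its pair sums are $n_A-n_i$, $i\in A$. Let $\Omega_A$, $\fa_A$, $\fb_A$ be the quantities attached to $q_A$. Then $\Omega_A+\Omega_{A^c}=\Omega$, where $\Omega$ now refers to all six frequencies. Computing the bracket, we find the symmetrized symbol $\frac1{20}\sum_{|A|=3}t_A$, where
\[
t_A=\varphi(n_A)F(\Omega_A),\qquad F(z)=K^{-1}\eta'\Big(\frac zK\Big)\eta\Big(\frac{\Omega-z}K\Big).
\]
We only use the following facts:
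\begin{equation}\label{F}
|F^{(k)}|\lesssim K^{-1-k},\qquad\text{and}\qquad t_A\ne0\ \Longrightarrow\ |\Omega_A|,|\Omega_{A^c}|\le2K .
\end{equation}

The basic cancellation is the following. Let $i\in A$ and $j\notin A$, and let $A'$ be obtained from $A$ by replacing $i$ with $j$. Put
\[
a=n_{A\setminus\{i\}},\qquad a'=n_{A^c\setminus\{j\}},\qquad\text{so that}\quad n_i+n_j=-a-a'.
\]
Then $n_A=n_i+a$, $n_{A'}=-(n_i+a')$, and
\[
\Omega_A-\Omega_{A'}=\omega(n_i)-\omega(n_i+a)-\omega(n_i+a')+\omega(n_i+a+a')=O(|aa'|n_*^{\dl}).
\]
Since $\varphi$ is odd and Lipschitz, we obtain
\begin{equation}\label{pair}
|t_A+t_{A'}|\lesssim\frac{|a|+|a'|}K+\frac{|aa'|\,n_*^\al}{K^2}.
\end{equation}

\medskip\noi
$\bullet$ {\bf Case 1:} $|n_1|,\dots,|n_4|\le n_*/100$, after relabeling.
\quad Then $|n_5|,|n_6|\ge\frac9{10}n_*$. We show that $|\sum_At_A|\lesssim n_*^{-\al}$.

First, we group the sets which contain exactly one of $5$ and $6$ into pairs $A,A'$ by exchanging these two indices. By \eqref{res}, $|\Omega_A|\sim|\Omega_{A'}|\sim|a|n_*^\al$, and the same holds for the complements with $a'$ in place of $a$. If $t_A$ or $t_{A'}$ is nonzero, it follows that $|a|,|a'|\lesssim Kn_*^{-\al}$. Thus \eqref{pair} is $O(n_*^{-\al})$.

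Next, consider the four sets $A_j=\{j,5,6\}$, $j\le4$. With $a=n_5+n_6$ and $z_0=\omega(n_5)+\omega(n_6)$, we have
\[
t_{A_j}=\varphi(n_j+a)\,F\big(z_0+\omega(n_j)-\omega(n_j+a)\big).
\]
We may assume that one of these is nonzero, say $t_{A_4}$. By \eqref{F}, we have $|a|\lesssim Kn_*^{-\al}$, and the quadruple $(\xi_1,\dots,\xi_4)=(n_1,n_2,n_3,n_4+a)\in\Gamma_4$ satisfies $|\sum\omega(\xi_j)|\le2K$. Define
\[
\psi(\xi)=\varphi(\xi)g(\xi),\qquad g(\xi)=F\big(z_0-a\,\omega'(\xi)\big).
\]
Since $\omega'$ is even, $\psi$ is odd. Taylor's formula gives
\[
|t_{A_j}-\psi(\xi_j)|\lesssim\frac{|a|}K+\frac{a^2n_*^\al}{K^2}\lesssim n_*^{-\al}.
\]
For $0<|\xi|\le n_*$ and $k=1,2,3$, the chain rule gives $|g^{(k)}(\xi)|\lesssim K^{-1}n_*^{-\al}|\xi|^{\al-k}$. Recalling that $|\varphi(\xi)|\le|\xi|$ and $n_*\le N$, we see that $\psi\in C^2$, that $\psi''$ is absolutely continuous, and that
\[
|\psi'''(\xi)|\lesssim K^{-1}n_*^{-\al}|\xi|^{\al-2}.
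\]
Lemma \ref{LEM:res} now yields $|\sum_j\psi(\xi_j)|\lesssim n_*^{-\al}$.

The four remaining sets $A_j^c$ are treated in the same way, with $F(z)$ replaced by $-F(\Omega-z)$.

\medskip\noi
$\bullet$ {\bf Case 2:} at least three of the $|n_j|$ exceed $n_*/100$.
\quad If $K\ge cn_*^{1+\al}$, the trivial bound $|t_A|\lesssim n_*/K$ suffices. Assume therefore that $K<cn_*^{1+\al}$, with $c$ small.

If $t_A\ne0$, then each of $q_A$ and $q_{A^c}$ has an entry of size at least $n_*/200$. Indeed, suppose that this fails for one of them. Then the three large frequencies belong to the other one, and $|n_A|<n_*/200$. All pair sums of the latter quadruple are then at least $n_*/200$ in size, which contradicts \eqref{res} and \eqref{F}. Hence, with $b=\jb{\fb_A}$ and $b'=\jb{\fb_{A^c}}$, \eqref{res} gives
\begin{equation}\label{small}
\fa_A\lesssim\frac{K}{n_*^{\dl}\,b},\qquad\fa_{A^c}\lesssim\frac{K}{n_*^{\dl}\,b'},\qquad
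\frac{n_*}b\lesssim\beta_A,\qquad\frac{n_*}{b'}\lesssim\beta_{A^c}.
\end{equation}
For the third bound, note that if $\fb_A<n_*/800$, then all entries of $q_A$ have size at least $n_*/400$ and $d_A\le2\fb_A$. The fourth bound is the same.

We select the indices to be exchanged by a partition of unity. For $i\in A$, let
\[
\zeta_{A,i}=\big(2\fa_A+\tfrac12-|n_A-n_i|\big)_+,\qquad\theta_{A,i}=\zeta_{A,i}\Big/\sum_{l\in A}\zeta_{A,l}.
\]
The denominator is at least $\fa_A+\frac12$. We have
\[
\sum_At_A=\sum_A\sum_{i\in A,\ j\notin A}\theta_{A,i}\,\theta_{A^c,j}\,t_A,
\]
and we group the terms by the involution $(A,i,j)\mapsto(A',j,i)$. Let $\Theta$ and $\Theta'$ be the weights of the two terms in one group. By symmetry, we may assume $\Theta t_A\ne0$. Then \eqref{small} holds, and
\begin{equation}\label{aa}
|a|\le2\fa_A,\qquad|a'|\le2\fa_{A^c}.
\end{equation}

We claim that
\begin{equation}\label{weights}
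|\Theta-\Theta'|\lesssim\frac{|a'|}b+\frac{|a|}{b'}.
\end{equation}
Let $A=\{i,k,l\}$. The quadruples $q_A$ and $q_{A'}$ share the pair sum $a$. Their other pair sums are related by
\[
n_k+n_j=-(n_l+n_i)-a',\qquad n_l+n_j=-(n_k+n_i)-a'.
\]
Therefore $|\theta_{A,i}-\theta_{A',j}|\lesssim|a'|/\jb{\fa_A}$, which is $O(|a'|/b)$ if $\fb_A\le10\jb{\fa_A}$. If $\fb_A>10\jb{\fa_A}$ and $|a'|\le\fb_A/2$, then $|a|=\fa_A$ by \eqref{aa}, and $\theta_{A,i}=\theta_{A',j}=1$. In the remaining case, $|a'|/b\gtrsim1$. The same argument applies to the complements, and \eqref{weights} follows.

Finally, write $\Theta t_A+\Theta't_{A'}=\Theta'(t_A+t_{A'})+(\Theta-\Theta')t_A$. By \eqref{pair}--\eqref{weights} and $b,b'\lesssim n_*$, this is
\[
\lesssim n_*^{-\dl}\Big(\frac1b+\frac1{b'}\Big)+\frac{n_*^{2-\al}}{bb'}\lesssim n_*^{-\al}\,\frac{n_*}b\,\frac{n_*}{b'}\lesssim n_*^{-\al}\beta_A\beta_{A^c}.\qedhere
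\]
\end{proof}

\subsection{Probabilistic estimates on the remainder}

Let $R_{K,M}$ be the part of $R_K$ with $M\le n_*<2M$, and set
\[
\RR_{K,M}(u)=\|X_{R_{K,M}}(u)\|_\F+\|DX_{R_{K,M}}(u)\|_{\rm op}.
\]

\begin{lemma}\label{LEM:rand}
We have $\|\RR_{K,M}\|_{L^2(\g)}\lesssim M^{-\dl/2}$.
\end{lemma}

\begin{proof}
Let $S=S(u)$ be the Hessian matrix of $R_{K,M}$ in Fourier variables:
\[
S(n_1,n_2)=30\sum_{\substack{n_3+\dots+n_6=-n_1-n_2\\ M\le n_*<2M}}r_K(n_1,\dots,n_6)\prod_{j=3}^6\ft u(n_j).
\]
We write $\|S\|$ for its norm on $\ell^2$. We first prove that
\begin{equation}\label{S}
\big\|\,\|S\|\,\big\|_{L^2(\g)}\lesssim M^{-\al+\eps}.
\end{equation}

\smallskip\noi
$\bullet$ {\bf Step 1:} a majorant.
\quad For dyadic $b\le M$, let $\mathcal I_b$ be the family of the nonempty sets
\[
\big\{n\in\Z:\ kb\le|n|<(k+2)b,\ \ M/400\le|n|\le2M\big\},\qquad k=0,1,\dots.
\]
Let $\mathcal I_{2M}$ consist of the single set $\{|n|\le2M\}$. Then
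\begin{equation}\label{beta}
\beta_A\lesssim\sum_{b\le2M}\frac Mb\sum_{I\in\mathcal I_b}\prod_{j\in A}\ind_I(n_j).
\end{equation}
Insert \eqref{beta} into \eqref{symbol}, and replace $n_*^{-\al}$ by $M^{-\al}$. Let $\wt S$ be the matrix obtained by using this nonnegative majorant, without the restriction on $n_*$, in place of $r_K$.

By Wick's formula, all moments $\E\prod_j\ft u(m_j)$ are nonnegative. Moreover, $\overline{\ft u(m)}=\ft u(-m)$. We may therefore expand the trace and argue as for the Hardy--Littlewood majorant property. For every integer $k\geq1$, this gives
\[
\E\|S\|^{2k}\le\E\operatorname{tr}(SS^*)^k\lesssim_k\E\operatorname{tr}(\wt S\wt S^*)^k\lesssim M\,\E\|\wt S\|^{2k}.
\]
Taking $k$ large, we see that it suffices to bound $\|\wt S\|$ by $M^{-\al+\eps}$ in every $L^q(\g)$.

\smallskip\noi
$\bullet$ {\bf Step 2:} estimate of the majorant.
\quad Let $f_I$ denote the projection of $f$ onto the frequencies in $I$. The bilinear form of $\wt S$, evaluated at $w,w'$, is a sum of $O(\log^2(2M))$ terms. Each is $M^{-\al}\frac Mb\frac M{b'}$ times a constant multiple of one of
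\begin{equation}\label{forms}
\int\Big(\sum_{I\in\mathcal I_b}u_I^2w_I\Big)\Big(\sum_{J\in\mathcal I_{b'}}u_J^2w'_J\Big),
\qquad\quad
\sum_{I\in\mathcal I_b}\int u_Iw_Iw'_I\,W,
\end{equation}
where $W=\sum_{J\in\mathcal I_{b'}}u_J^3$. We show that both forms have norm $\lesssim M^\eps\frac bM\frac{b'}M$ in $L^q(\g)$.

Let $I^*=I+I+I$. For $b\le M$, this set lies within distance $6b$ of $\{\pm kb,\pm3kb\}$. Hence, for each $b$, the sets $I$ have bounded overlap, so do the sets $I^*$, and $\#I^*\lesssim b$. Since $\al>1$, we have $\E\,u_I(x)^2\lesssim b/M$, also for $b=2M$. By \eqref{sup},
\begin{equation}\label{window}
\big\|\max_{I\in\mathcal I_b}\|u_I\|_{L^\infty_x}\big\|_{L^q(\g)}\lesssim M^\eps(b/M)^{1/2}.
\end{equation}
Almost orthogonality gives $\|\sum_Iu_I^2w_I\|_{L^2}\lesssim\max_I\|u_I\|_{L^\infty}^2\|w\|_{L^2}$. This settles the first form in \eqref{forms}.

The second form has norm $\lesssim\max_I\|u_I\|_{L^\infty}\max_I\|W_{I^*}\|_{L^\infty}$. By \eqref{sup}, \eqref{window}, and the translation invariance of $\g$, it remains to check that
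\begin{equation}\label{W}
\E|W_{I^*}(x)|^2=\sum_{n\in I^*}\E|\ft W(n)|^2\lesssim\frac bM\Big(\frac{b'}M\Big)^2.
\end{equation}
With $\ld_n=(1+|n|^\al)^{-1}$, Wick's formula gives
\[
\E\big|\ft{u_J^3}(n)\big|^2=6\sum_{\substack{m_1+m_2+m_3=n\\ m_j\in J}}\ld_{m_1}\ld_{m_2}\ld_{m_3}+9\Big(\sum_{m\in J}\ld_m\Big)^2\ld_n\ind_J(n),
\]
and only $O(1)$ sets $J$ contribute for each $n$. If $b'\le M$, this is $O(b'^2M^{-3})$, and \eqref{W} follows. If $b'=2M$, it is $O(\jb n^{-\al})$. The sum over $I^*$ is then always $O(1)$. It is $O(b/M)$ for $b\ll M$, because $|n|\gtrsim M$ on $I^*$ in that case. This proves \eqref{W}, and hence \eqref{S}.

\smallskip\noi
$\bullet$ {\bf Step 3:} conclusion.
\quad Write $X=X_{R_{K,M}}$. Since only the frequencies $|n|<2M$ occur, $\|DX\|_{\rm op}\lesssim M\|S\|$. By \eqref{S}, this is $O(M^{-\dl+\eps})$ in $L^2(\g)$.

Fix $n\ne0$, and condition on the modes $|m|<|n|/5$. Each monomial in $\ft X(n)$ has five frequencies with sum $n$. The conditioned ones cannot add up to $n$, so the others have a nonzero sum. Thus $\ft X(n)$ has conditional mean zero. The Gaussian Poincar\'e inequality in the remaining modes gives
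\[
\E|\ft X(n)|^2\lesssim n^2\sum_{|m|\ge|n|/5}\ld_m\,\E|S(-n,m)|^2\lesssim\jb n^{-\al}M^2\,\E\|S\|^2 .
\]
Since $s<\al/2$, \eqref{sup} and \eqref{S} show that $\|X\|_\F$ is $O(M^{-\dl+2\eps})$ in $L^2(\g)$.
\end{proof}

In \eqref{defect}, the remainder is evaluated at $u_K$, which is not Gaussian. We handle this by a change of variables, as in the quasi-invariance argument of Tzvetkov \cite{TZ}.

\begin{lemma}\label{LEM:psi}
For all finite $B$ and $q$, we have
\[
\big\|\ind_{\{\|u\|_{L^2}\le B\}}\,\RR_{K,M}\circ\Psi_K\big\|_{L^q(\g)}\lesssim_BM^{-\dl/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{homol}, we have
\[
\Delta_K(u):=H_2(u_K)-H_2(u)=\int_K^\infty\dot G_{K'}(u_{K'})\frac{dK'}{K'}.
\]
Since $\Psi_K$ preserves the Lebesgue measure and the $L^2$-norm, every $f\ge0$ satisfies
\begin{equation}\label{cov}
\int\ind_{\{|\Delta_K|\le\ld\}}\,f\circ\Psi_K\,d\g\le e^\ld\int f\,d\g .
\end{equation}

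The symbol of $\dot G_K$ is bounded. On its support, $\fa\ge1$ and $K^{1/3}\lesssim n_*\lesssim K^{1/\dl}$. In particular, no two frequencies add up to zero. Wick's formula and the Cauchy--Schwarz inequality, respectively, give
\begin{equation}\label{Gdot}
\|\dot G_K\|_{L^2(\g)}^2\lesssim\sum_{|n|\gtrsim K^{1/3}}\jb n^{-\al}\lesssim K^{-\dl/3},\qquad|\dot G_K(u)|\lesssim K^{2/\dl}\|u\|_{L^2}^4 .
\end{equation}

Let $K_1\ge1$. If $\sup_{K\ge K_1}|\Delta_K|>1$, we consider the largest $K$ with $|\Delta_K|=1$ and find that
\[
\int_{K_1}^\infty\ind_{\{|\Delta_K|\le1\}}|\dot G_K(u_K)|\frac{dK}K\ge1 .
\]
By \eqref{cov}, \eqref{Gdot}, and hypercontractivity, the $L^r(\g)$-norm of this integral is at most $Cr^2K_1^{-\dl/6}$ for all $r\geq2$. The event therefore has probability $\lesssim\exp(-cK_1^{\dl/12})$. Outside this event, if $\|u\|_{L^2}\le B$, the second bound in \eqref{Gdot} gives $\sup_{K\ge1}|\Delta_K|\lesssim_BK_1^{2/\dl}$. Hence, for some $c>0$,
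\[
\g\Big(\|u\|_{L^2}\le B,\ \sup_{K\ge1}|\Delta_K|>\ld\Big)\lesssim e^{-c\ld^c}.
\]
We combine this with \eqref{cov}, Lemma \ref{LEM:rand}, and \eqref{tail} with $k=5$. For $\ld\geq1$, we obtain
\[
\g\big(\|u\|_{L^2}\le B,\ \RR_{K,M}(u_K)>\ld^5M^{-\dl/2}\big)\lesssim e^{\ld}e^{-c\ld^2}+e^{-c\ld^c}.
\]
The lemma follows by integrating in $\ld$.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:lin}}

Choose $K_0=K_0(\Lambda)$ such that $\Lambda^2K_0^{-\dl/6}\ll1$. Let $u\in\BB$. By Lemma \ref{LEM:chi} and a continuity argument, $\|u_K\|_\F\le2\Lambda$ for $K\ge K_0$. By the same lemma, the propagator of
\begin{equation}\label{prop}
K\partial_Kw_K=DX_{\chi_K}(u_K)\,w_K
\end{equation}
between any two points of $[K_0,\infty)$ has norm at most $2$, both on $\F$ and on $H^{-1}$. In particular, $\|D\Psi_K(u)^{\pm1}\|_{\rm op}\le2$. We define
\[
\rho_M(u)=\int_{K_0}^\infty\RR_{K,M}(\Psi_K(u))\,\frac{dK}K .
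\]

Only $K\lesssim M^3$ contributes, so (i) follows from Lemma \ref{LEM:psi}. Since $\BB$ is convex, $\Psi_K$ is $2$-Lipschitz on $\BB$ for the $H^{-1}$-norm. The polynomial $R_{K,M}$ involves only the frequencies $|n|<2M$, and its coefficients are $O(M^2)$. This gives (ii).

For (iii), note first that \eqref{defect} and Duhamel's formula for \eqref{prop} give $\|y_K(u)\|_\F\le2\rho(u)$ for $K\ge K_0$. Given $w\in E_N$, set $w_K=D\Psi_K(u)w$ and $z_K=Dy_K(u)w$. Differentiating \eqref{defect}, we find
\[
K\partial_Kz_K=DX_{\chi_K}(u_K)\,z_K+6\,T_K(u_K,y_K,w_K)+DX_{R_K}(u_K)\,w_K .
\]
Duhamel's formula and Lemma \ref{LEM:chi} then yield
\begin{equation}\label{Dy}
\|Dy_{K_0}(u)\|_{\rm op}\lesssim\rho(u).
\end{equation}

Next, up to the factor $\frac\kappa4\prod p(n_j/N)$, the symbol of $G_{K_0}$ is
\[
\eta(\Omega/K_0)-\ind_{n_1+n_2=0}-\ind_{n_1+n_3=0}-\ind_{n_1+n_4=0}.
\]
If no pair sum vanishes, it is supported in $n_*\lesssim K_0^{1/\dl}$ by \eqref{res}. If exactly one vanishes, it is zero. The remaining terms are multiples of $|\ft u(n)|^4$, and they contribute at most $C\sup_n|n||\ft u(n)|^2\le C\|u\|_\F^2$ to $\|DX_{G_{K_0}}(u)\|_{\rm op}$. Hence
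\begin{equation}\label{DG}
\|DX_{G_{K_0}}(u_{K_0})\|_{\rm op}\lesssim_\Lambda1 .
\end{equation}

Along a solution $u(t)=\Phi_tu$, we have
\[
\dt\Psi_{K_0}(u(t))=X_{H_{K_0}}\big(\Psi_{K_0}(u(t))\big)+y_{K_0}(u(t)).
\]
We differentiate with respect to the initial datum. With $w(t)=D\Phi_t(u)w$ and $\wt w(t)=D\Psi_{K_0}(u(t))w(t)$, this gives
\[
\dt\wt w=\dx|D|^\al\wt w+DX_{G_{K_0}}\big(\Psi_{K_0}(u(t))\big)\wt w+Dy_{K_0}(u(t))\,w(t).
\]
The first operator on the right is skew-adjoint on $H^{-1}$, and the $H^{-1}$-norms of $w(t)$ and $\wt w(t)$ agree up to a factor $2$. Now (iii) follows from \eqref{Dy}, \eqref{DG}, and Gronwall's inequality. \qed

\section{Global well-posedness and invariance}\label{SEC:5}

\subsection{Comparison with the truncated flow}

By the symmetry $(t,x)\mapsto(-t,-x)$, it suffices to consider positive times. Let $N'\le\infty$, with $\Pi_\infty=\operatorname{Id}$. We call a random element $v$ of $C([0,T];H^{-1})$ an {\it admissible solution of order $N'$} if
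\begin{equation}\label{adm}
\E f(v(t))\le C_0\|f\|_{L^8(\g)}\qquad\text{for all $t\in[0,T]$ and all Borel $f\ge0$,}
\end{equation}
and if $v$ a.s.~solves \eqref{trunc} with $Q=\Pi_{N'}$ in the sense of distributions. By \eqref{consist} and \eqref{adm}, $\NN_Q(v)\in L^2([0,T]\times\T)$ a.s. The Fourier coefficients of $v$ are therefore absolutely continuous in $t$. Constants below may depend on $C_0$ and $T$, but not on $N'$.

\begin{lemma}\label{LEM:apriori}
Every admissible solution satisfies $\E\sup_{t\le T}\|v(t)\|_\F\lesssim1$.
\end{lemma}

\begin{proof}
For $q\ge2$, the equation gives
\[
\sup_{t\le T}|\ft v(t,n)|^q\le|\ft v(0,n)|^q+q|n|\int_0^T|\ft v(t,n)|^{q-1}\|\NN_Q(v(t))\|_{L^2}\,dt .
\]
By \eqref{adm} and \eqref{consist}, the expectation is $O(\jb n^{1-(q-1)\al/2})$. We multiply by $\jb n^{sq}$ and sum over $n$. Since $s<\al/2$, the sum converges for large $q$.
\end{proof}

\begin{proposition}\label{PROP:comp}
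Let $\Lambda\ge1$ and $2\le N\le N'\le\infty$, with $N$ finite. Every admissible solution of order $N'$ satisfies
\[
\PP\Big(\sup_{t\le T}\|v(t)\|_\F\le\Lambda,\ \ \sup_{t\le T}\big\|v(t)-\Phi^{P_N}_t\Pi_Nv(0)\big\|_{H^{-1}}>N^{-\dl/8}\Big)\lesssim_\Lambda(\log N)^{-2}.
\]
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Write $\Phi_t=\Phi_t^{P_N}$ and $Z(t)=\Pi_Nv(t)$. Then
\[
\dt Z=X_H(Z)+\dx e,\qquad e=\Pi_N\big(\NN_{\Pi_{N'}}(v)-\NN_{P_N}(v)\big).
\]
For $0\le r\le t\le T$, set $Y(r,t)=\Phi_{t-r}(Z(r))$. This interpolates between $Y(0,t)=\Phi_t\Pi_Nv(0)$ and $Y(t,t)=Z(t)$, and
\begin{equation}\label{dY}
\partial_rY(r,t)=D\Phi_{t-r}(Z(r))\,\dx e(r).
\end{equation}

\smallskip\noi
$\bullet$ {\bf Step 1:} the good event.
\quad Let $\BB$ and $\rho_M$ be given by Proposition \ref{PROP:lin} with radius $\Lambda+2$. Set $L=N^{\dl/(16C_1)}$, and define on $E_N$
\[
h(u)=\|(1-\Pi_L)u\|_\F+\ind_\BB(u)\sum_{M>L}\rho_M(u).
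\]
By Proposition \ref{PROP:lin} (i) and $s<\al/2$, we have $\|h\|_{L^q(\g)}\lesssim L^{-c}$ for all $q<\infty$, with $c>0$ independent of $q$. By (ii), $h$ is Lipschitz on $\BB$ for the $H^{-1}$-norm, with constant $O(N^{C_1})$. Let $0=t_0<\dots<t_J=T$ be a uniform grid with $J\sim N^{2C_1+6}$.

Assume that $\sup_{t\le T}\|v(t)\|_\F\le\Lambda$. In particular, $\|Y(r,t)\|_{L^2}=\|Z(r)\|_{L^2}\lesssim\Lambda$. We discard the events on which one of the following fails:
\begin{gather}
\|e\|_{L^2([0,T];L^2)}\le N^{-\dl/4},\label{E1}\\
\int_0^T\rho(Z(t))\,dt\le(\log N)^{1/2},\label{E2}\\
h(Y(t_j,t_k))\le1\quad\text{for all }j\le k.\label{E3}
\end{gather}
We use \eqref{adm} and Markov's inequality in each case. By \eqref{consist}, the first event has probability $O(N^{-\dl/2})$. By Proposition \ref{PROP:lin} (i) and a fourth moment bound, the second has probability $O((\log N)^{-2})$. By \eqref{transfer}, the third has probability $O(J^2L^{-cq})$ for every $q$, which is $O(N^{-1})$.

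\smallskip\noi
$\bullet$ {\bf Step 2:} a continuity argument.
\quad Suppose that, for some $r_0\in[0,T]$ and all $r_0\le r\le t\le T$,
\begin{equation}\label{boot}
\|Y(r,t)\|_\F\le\Lambda+2,\qquad h(Y(r,t))\le3,\qquad\|Y(r,t)-Z(t)\|_{H^{-1}}\le N^{-\dl/8}.
\end{equation}
This is true for $r_0=T$ by \eqref{E3}. We show that all three bounds improve.

Using Proposition \ref{PROP:lin} (ii) for $M\le L$ and the bound on $h$ for $M>L$, we have
\[
\rho(Y(r,t))\le\rho(Z(t))+CL^{C_1}N^{-\dl/8}+3\le\rho(Z(t))+4 .
\]
Proposition \ref{PROP:lin} (iii) and \eqref{E2} then give
\[
\|D\Phi_{t-r}(Z(r))\|_{\rm op}\le Ce^{C\sqrt{\log N}}\le N^{\dl/16}.
\]
By \eqref{dY} and \eqref{E1}, it follows that
\begin{equation}\label{holder}
\|Y(r,t)-Y(r',t)\|_{H^{-1}}\le N^{-3\dl/16}|r-r'|^{1/2},\qquad r_0\le r\le r'\le t .
\end{equation}
Taking $r'=t$ improves the third bound in \eqref{boot} to $\frac12N^{-\dl/8}$.

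Let $t_j$ and $t_k$ be the smallest grid points with $t_j\ge r$ and $t_k\ge t$. Since $\|\dt Y\|_{H^{-1}}=\|X_H(Y)\|_{H^{-1}}\lesssim N^2$, \eqref{holder} gives
\[
\|Y(r,t)-Y(t_j,t_k)\|_{H^{-1}}\lesssim N^2J^{-1/2}\sim N^{-C_1-1}.
\]
Both points lie in $\BB$. Hence \eqref{E3} implies $h(Y(r,t))\le2$. Finally,
\[
\|\Pi_LY(r,t)\|_\F\le\Lambda+CL^2N^{-\dl/8}\le\Lambda+1,\qquad\|(1-\Pi_L)Y(r,t)\|_\F\le2,
\]
so that $\|Y(r,t)\|_\F\le\Lambda+1$.

The map $Y$ is uniformly continuous with values in $E_N$, and $h$ is continuous on $\BB$. Therefore the set of $r_0$ for which \eqref{boot} holds is open and closed in $[0,T]$, and it contains $0$. Thus $\|Y(0,t)-Z(t)\|_{H^{-1}}\le\frac12N^{-\dl/8}$ for all $t$. Since $\|v(t)-Z(t)\|_{H^{-1}}\lesssim\Lambda/N$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{THM}}

Define
\begin{equation}\label{V}
V_tu_0=\lim_{k\to\infty}\Phi_t^{P_{2^k}}\Pi_{2^k}u_0,\qquad U_tu_0=\tau_{3\kappa t\|u_0\|_{L^2}^2}V_tu_0,
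\end{equation}
on the Borel set of those $u_0\in L^2$ for which the limit exists in $H^{-1}$, locally uniformly in $t$. This set is translation invariant, and $V_t$ commutes with translations. By Lemma \ref{LEM:apriori}, Proposition \ref{PROP:comp}, and the Borel--Cantelli lemma, every admissible solution of order $\infty$ satisfies
\begin{equation}\label{unique}
v(t)=V_t(v(0))\quad\text{for all }t\in[0,T],\ \text{ a.s.,}
\end{equation}
where the limit in \eqref{V} is taken on $[0,T]$.

\medskip\noi
$\bullet$ {\bf Existence and invariance.}
\quad It suffices to treat $B<\infty$. Indeed, \eqref{V} does not depend on $B$, and in the defocusing case the measures \eqref{gibbs} converge in total variation as $B\to\infty$.

Let $u_0$ have law $\mu$, and set $v^{N'}(t)=\Phi_t^{\Pi_{N'}}u_0$. By Lemma \ref{LEM:int}, $d\mu/d\g\in L^2(\g)$. Hence \eqref{transfer} with $q=2$ shows that $v^{N'}$ is admissible of order $N'$, with $C_0$ independent of $N'$. For $N',N''\ge N$, Proposition \ref{PROP:comp} compares both $v^{N'}$ and $v^{N''}$ with $\Phi_t^{P_N}\Pi_Nu_0$. Together with Lemma \ref{LEM:apriori}, this shows that $\{v^{N'}\}$ is Cauchy in probability in $C([0,T];H^{-1})$. Since $s<\al/2$ is arbitrary, interpolation with Lemma \ref{LEM:apriori} gives convergence in probability to a limit $v$ in $C([0,T];H^\sigma)$ for every $\sigma<\frac{\al-1}2$. In particular, $\|v(t)\|_{L^2}=\|u_0\|_{L^2}$.

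Let $\mu_{N'}$ be the measure \eqref{gibbs} with $\int u^4$ replaced by $\int(\Pi_{N'}u)^4$. It is invariant under $\Phi_t^{\Pi_{N'}}$, because this flow conserves both $\|u\|_{L^2}$ and $\|\Pi_{N'}u\|_{L^2}$. By Lemma \ref{LEM:int}, $\mu_{N'}\to\mu$ in total variation. Hence $v(t)$ has law $\mu$ for every $t$. It follows that $v$ satisfies \eqref{adm}, and that $v\in L^q([0,T]\times\T)$ a.s.~for all $q<\infty$.

For $L\le N'$, \eqref{consist} and \eqref{adm} give
\[
\E\big\|\NN_{\Pi_{N'}}(v^{N'}(t))-\NN_{\Pi_L}(v^{N'}(t))\big\|_{L^2}+\E\big\|\NN(v(t))-\NN_{\Pi_L}(v(t))\big\|_{L^2}\lesssim L^{-\dl/2}.
\]
The map $\NN_{\Pi_L}$ is continuous. Letting $N'\to\infty$ and then $L\to\infty$, we see that $v$ solves \eqref{trunc} with $Q=\operatorname{Id}$. Thus $v$ is admissible of order $\infty$. As $T$ is arbitrary, \eqref{unique} shows that \eqref{V} is defined $\mu$-a.s.~and that $v(t)=V_tu_0$.

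Undoing the translation, we find that $U_tu_0$ solves \eqref{eq}. Likewise, the solution of \eqref{galerkin} is
\[
u^N(t)=\tau_{3\kappa t\|\Pi_Nu_0\|_{L^2}^2}\Pi_Nv^N(t),
\]
and it converges to $U_tu_0$. This proves (i).

Let $x_0$ be uniformly distributed on $\T$ and independent of everything else. If $w$ has law $\mu$, so does $\tau_{x_0}w$. Conditioning on $w$, we see that $w\mapsto\tau_{c\|w\|_{L^2}^2}w$ preserves $\mu$ for every $c\in\R$. Since $V_t$ preserves $\mu$ and the $L^2$-norm, we conclude that $(U_t)_*\mu=\mu$.

\medskip\noi
$\bullet$ {\bf Uniqueness and the group property.}
\quad Let $u$ be as in (iii), where $B=\infty$ is allowed if $\kappa=1$. By Fubini's theorem, $u\in L^6([0,T]\times\T)$ a.s. With $x_0$ as above, set
\[
v(t)=\tau_{x_0-y(t)}u(t),\qquad y(t)=3\kappa\int_0^t\|u(r)\|_{L^2}^2\,dr .
\]
Then $v$ solves \eqref{trunc} with $Q=\operatorname{Id}$. Conditionally on $u$, the shift $x_0-y(t)$ is uniform. Hence $v(t)$ has the same law as $\tau_{x_0}u(t)$, and this law is at most $C\mu$. Therefore $v$ is admissible. By \eqref{unique}, we have $u(t)=\tau_{y(t)}V_t(u(0))$ a.s. In particular, $\|u(t)\|_{L^2}$ is constant, and so $u(t)=U_t(u(0))$. This proves (iii).

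Finally, for fixed $r$, the process $t\mapsto U_{t+r}u_0$ is a solution with law $\mu$ at each time. By (iii), it coincides a.s.~with $t\mapsto U_t(U_ru_0)$. This completes the proof of (ii). \qed

\end{document}
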